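\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fpb}{\bar{\mathfrak{p}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bE}{\mathbf{E}}
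\newcommand{\bl}{\mathbf{l}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\inv}{inv}

\title[$p$-adic theta lifts and the Bloch--Kato conjecture]{$p$-adic Theta Lifts and the Bloch--Kato Conjecture in Rank Zero for Definite Unitary Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be an imaginary quadratic field, and let $\Pi$ be a regular conjugate symplectic cuspidal representation of $GL_n(\A_K)$ which comes from a definite unitary group and whose archimedean exponents all have the same sign. This is the range of anticyclotomic twists of large infinity type. We prove that $L(1/2,\Pi)\neq 0$ implies the vanishing of the Bloch--Kato Selmer group, for every $n\ge 2$ and every split prime $p\ge 5$ at which the Galois representation is irreducible. There is no hypothesis of ordinarity, of good reduction, or on the residual representation. In particular the theorem applies to twists of symmetric powers of newforms. The proof uses no algebraic cycles. We show by an Eisenstein congruence that the zeros of a square-root $p$-adic $L$-function carry Selmer classes, and then reverse this implication by following the zero of an Euler factor into a tamely ramified family.
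\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Previous results on anticyclotomic central values and Selmer groups}

Let $K$ be an imaginary quadratic field, $f$ a newform satisfying the Heegner hypothesis, and $\chi$ an anticyclotomic Hecke character whose infinity type is large compared with the weight of $f$. The central value of the $L$-function of $f/K\otimes\chi$ is then essentially the square of a sum of Maass--Shimura derivatives of $f$ at CM points. When $p$ splits in $K$, Katz's theory \cite{Katz} interpolates such sums, and this gives the $p$-adic $L$-function of Bertolini--Darmon--Prasanna \cite{BDP}. The interpolation problem at non-split primes is the subject of work of Kriz \cite{Kriz}, which was the starting point of this article, and of Andreatta--Iovita \cite{AI}.

The main purpose of these constructions is to relate central values to Selmer groups. The first prediction of Bloch and Kato \cite{BlochKato} is that a nonzero central value forces the Selmer group to vanish. For Hecke characters this follows from the theory of elliptic units \cite{CW,Rubin}. For $f/K\otimes\chi$ it was proved in many cases by Castella--Hsieh \cite{CH}, using generalized Heegner cycles and the formula of \cite{BDP}; see also \cite{CD}.

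In arbitrary rank, the closest results we know are the following. Liu--Tian--Xiao--Zhang--Zhu \cite{LTXZZ} treat $GL_n\times GL_{n+1}$, and Peng \cite{Peng} and Corato-Zanarella \cite{CZ} treat $GL_{2r}$. These works use level raising and cycles on unitary Shimura varieties. They concern representations of minimal weight, whose archimedean exponents are symmetric about $0$, at primes satisfying a list of admissibility conditions. They do not reach twists of large infinity type.

The opposite implication, from the vanishing of an $L$-value to the existence of a Selmer class, belongs to the method of congruences begun by Ribet \cite{Ribet}. For unitary groups this method has been developed by Bella\"iche--Chenevier \cite{BC}, Skinner--Urban \cite{SU}, Hsieh \cite{Hsieh}, Eischen--Wan \cite{EW} and Castella--Liu--Wan \cite{CLW}, among others.

\subsection{Outline of the proof}

The square root of the central value is a theta lift between two definite unitary groups of rank $n$. Such a lift is a sum of derivatives of theta functions on CM abelian varieties, and so it can be interpolated when $p$ splits. We obtain elements $\cL_Q$ in one $p$-adic variable and one tame variable for each prime in a finite set $Q$. The theta lift to $U(n+1,1)$ is a $p$-adic Eisenstein series with constant term $\cL_Q$. At a zero of $\cL_Q$ it is cuspidal, and Ribet's method produces a Selmer class (Theorem \ref{thm:converse}).

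This is the wrong implication, and we reverse it as follows. Add to $Q$ a prime whose Euler factor $e$ vanishes at the point of interest, and let $t$ be its tame variable. If the central value is nonzero, then to first order the new element is $ae+bt$ with $a\neq 0$. Its zero locus is therefore smooth and transverse to the hyperplane $t=0$, and it carries Selmer classes. But if the Selmer group has dimension two, the prime can be chosen so that the Selmer group dies in every direction transverse to $t=0$. This is a contradiction. A Chebotarev argument reduces the general case to dimensions one and two. Dimension one cannot be dismissed by parity, since we do not assume the parity conjecture. To exclude it we show that the class produced by the congruence has vanishing cyclotomic height, and then vary this height.

Several of the ingredients have antecedents. The tame families are horizontal $p$-adic $L$-functions in the sense of Kriz--Nordentoft \cite{KN}. We take limits of them with ultraprimes, following Scholze \cite{Scholze} and Sweeting \cite{Sweeting}. The presentation of a Selmer complex by a skew-Hermitian matrix is due to Mazur--Rubin \cite{MR}. The idea that congruences or main conjectures at all tame levels can do the work of an Euler system appears in work of Kurihara \cite{Kurihara} and Urban \cite{Urban}. We control monodromy in families by Hecke operators at the bad primes; see Mundy \cite{Mundy} for a general method of this kind.

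\subsection{Main Results}

Fix $K\subset\C$, with quadratic character $\eta$ and complex conjugation $c$. Let $n\ge 2$, and let $\Pi$ be a cuspidal automorphic representation of $GL_n(\A_K)$ satisfying the following conditions.
\begin{enumerate}
\item[(D)] The parameter of $\Pi_\infty$ is $\bigoplus_i (z/\bar z)^{a_i}$, where $a_1>\dots>a_n>0$ and $a_i\in\frac12+\Z$.
\item[(U)] For a unitary Hecke character $\mu$ with $\mu|_{\A_\Q^\times}=\eta^n$, the representation $\Pi\otimes\mu$ is the base change of an automorphic representation $\pi$ of the unitary group of a definite Hermitian space $W$.
\end{enumerate}
The case where all $a_i$ are negative follows by conjugation. Condition (U) does not depend on $\mu$. By the endoscopic classification \cite{Mok,KMSW}, a conjugate self-dual $\Pi$ satisfying (D) satisfies (U) whenever $n\not\equiv 2\pmod 4$, and also whenever $\Pi$ is square-integrable at a non-split finite place.

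Let $p$ be a prime and $\iota:\C\cong\C_p$ an isomorphism. Let $M$ be the $n$-dimensional $p$-adic representation of $G_K$ with $L(M,s)=L(s+1/2,\Pi)$. It satisfies $M^c\cong M^\vee(1)$.

\begin{theorem}\label{thm:main}
Let $\Pi$ satisfy \textup{(D)} and \textup{(U)}. Suppose that $p\ge5$ splits in $K$ and that $M$ is absolutely irreducible. Then
$$L(1/2,\Pi)\neq 0\quad\Longrightarrow\quad H^1_f(K,M)=0.$$
\end{theorem}

The components of $\Pi$ above $p$ are arbitrary. Irreducibility is expected to hold always. For symmetric powers it follows from the open image theorem, and automorphy is due to Newton--Thorne \cite{NT}.

\begin{corollary}
Let $f$ be a non-CM newform of even weight $k$ and trivial character, and let $m\ge1$. If $m\equiv1\pmod 4$, assume that $f$ is Steinberg at some prime which does not split in $K$. Let $\psi$ be a unitary Hecke character of $K$ with
$$\psi|_{\A_\Q^\times}=\eta^{m+1},\qquad \psi_\infty(z)=(z/\bar z)^b,\qquad |b|>m(k-1)/2.$$
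If $L(1/2,\Sym^m f/K\otimes\psi)\ne0$, then the Bloch--Kato Selmer group of the associated $p$-adic representation of $G_K$ vanishes for every prime $p\ge 5$ split in $K$ and every $\iota$.
\end{corollary}

We do not treat non-split $p$. The argument of Section \ref{sec:key} needs the $p$-adic $L$-functions to be bounded.

\section{Preliminaries for the construction of the $p$-adic theta lifts}

Henceforth we assume the hypotheses of Theorem \ref{thm:main}, including $L(1/2,\Pi)\ne0$, and we omit $\iota$ from the notation. Let $\fp$ be the place of $K$ induced by $\iota$. Let $E$ be a finite extension of $\Q_p$, enlarged whenever necessary. Uniformizers correspond to geometric Frobenius elements, so that $|\cdot|$ corresponds to the cyclotomic character $\eps$, whose Hodge--Tate weight is $1$. Let $S$ be a finite set of primes containing $p$ and all primes at which our data ramify.

\subsection{Galois representations and Selmer groups}

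We use the endoscopic classification for unitary groups \cite{Mok,KMSW}, whose remaining inputs are supplied by \cite{AGIKMS,HD}. Together with \cite{Car1,Car2,BCsign} and the works on which they rest, it gives the following.

\begin{theorem}\label{thm:galois}
Let $\sigma$ be a cohomological cuspidal representation of the unitary group of a Hermitian space of dimension $\equiv n\pmod 2$. There is a semisimple de Rham representation $\rho_\sigma$ of $G_K$ attached to $\BC(\sigma)\mu^{-1}|\cdot|^{1/2}$, with $\rho_\sigma^c\cong\rho_\sigma^\vee(1)$. If $\BC(\sigma)\mu^{-1}$ has archimedean exponents $a_i$, the Hodge--Tate weights of $\rho_\sigma$ are $\frac12+a_i$ at $\fp$ and $\frac12-a_i$ at $\fpb$.

Suppose that $\BC(\sigma)$ is cuspidal, or that the $a_i$ differ from one another by at least $2$. Then $\sigma$ is tempered and has multiplicity one. At every finite place $\rho_\sigma$ is pure of weight $-1$ and compatible with the local Langlands correspondence. In the cuspidal case, the pairing between $\rho_\sigma$ and $\rho_\sigma^c$ can be taken symmetric.
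\end{theorem}

Thus $M=\rho_\pi$. For a twist $N$ of $M$, unramified outside a finite set $\Sigma$ of places containing those above $S$, put
$$\Sel(N)=\ker\bigl(H^1(G_{K,\Sigma},N)\to H^1(K_{\fpb},N)\bigr).$$
By purity, $H^0(K_v,M)=H^2(K_v,M)=0$ for all finite $v$. Hence $H^1(K_v,M)=0$ for $v\nmid p$. By (D), the subspace $H^1_f(K_v,M)$ is everything for $v=\fp$ and zero for $v=\fpb$. Therefore
$$H^1_f(K,M)=\Sel(M).$$
We write $N[s]$ for the first-order cyclotomic deformation $N\otimes(1+s\log\eps)$, where $s^2=0$.

\subsection{Anticyclotomic characters}

Let $T$ be the norm-one torus of $K$, and $h_0$ its class number. For $a\in T(\A_f)$ write $a^{h_0}=\alpha u'$, with $\alpha\in T(\Q)$ and $u'$ in the maximal compact subgroup. Then $u=(u')^{(p-1)\#\cO_K^\times}$ depends only on the class of $a$ modulo $T(\Q)$. For a split prime $\ell$ with a chosen prime of $\overline{\Q}$ above it, we obtain a homomorphism
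$$u_\ell:T(\Q)\backslash T(\A_f)\to\Z_\ell^\times .$$
It is unramified away from $\ell$ and trivial at non-split primes. On $\Z_\ell^\times$ it is $a\mapsto a^h$, where $h=h_0(p-1)\#\cO_K^\times$.

Let $\gamma$ be the multiple of $\log u_p$ with image $\Z_p$. For $\ell\ne p$ and $p^{k_\ell}\,\|\,\ell-1$, let $\lambda_\ell$ be the discrete logarithm of $u_\ell$ in $\Z/p^{k_\ell}$, normalized by a fixed compatible system of $p$-power roots of unity. For a finite set $Q$ of split primes outside $S$, put
$$\Gamma_Q=\Z_p\times\prod_{\ell\in Q}\Z/p^{k_\ell}.$$
Through $(\gamma,(\lambda_\ell))$, a character $\chi$ of $\Gamma_Q$ gives a character of $T(\Q)\backslash T(\A_f)$. Through $z\mapsto z/\bar z$ it gives a character of $G_K$, and we put $M_\chi=M\otimes\chi$. We call $\chi$ \emph{classical} if it is $u_p^j$ times a character of the finite factor, with $j\ge0$. It is then the avatar of an automorphic character of $T$ which is unramified at $p$ and has infinity type $k=hj$. Classical characters span a dense subspace of the continuous functions on $\Gamma_Q$. We twist forms on unitary groups by $\chi\circ\det$, and write this twist as $\varphi\chi$.

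\subsection{The theta correspondence}\label{sec:theta}

We use $\mu$ as the splitting character on both sides. We take $\mu$ unramified at $p$, and we suppress the twist by $\mu$ in weights and exponents.

Since $L(1/2,\Pi)\neq0$, the root number is $+1$. By the epsilon dichotomy \cite{HKS,GI,Paul}, there is a Hermitian space $V$ of dimension $n$ to which all local components of $\pi$ lift. By (D) it is definite. By the Rallis inner product formula \cite{Yamana}, the global lift is nonzero. Let $\tau$ be its complex conjugate. The lifts
$$\theta_W(\varphi,\Phi)(g)=\int_{[U(V)]}\theta(x,g;\Phi)\varphi(x)\,dx,\qquad\varphi\in\tau,$$
then span $\pi$. At a split prime $q$ the Weil representation is realized on $\mathcal S(M_n(\Q_q))$, with $U(V)$ acting on the left and $U(W)$ on the right. At infinity it is realized in the same way on polynomials on $M_n(\C)$. Condition (D) says exactly that $\pi_\infty$ occurs there.

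Let $H=L_+\oplus L_-$ be a hyperbolic plane, where $L_+$ has the sign of $W$. Put $G=U(W\oplus H)$. It has signature $(n+1,1)$ and a parabolic subgroup with Levi factor $K^\times\times U(W)$. The coinvariants of the local Weil representation for $U(V)\times G$ tensored with $\tau_q\chi$ have finite length and a unique irreducible quotient \cite{GT,Minguez}. We call this quotient $\theta_q(\chi)$.

\begin{definition}
A character $\chi$ of $\Gamma_Q$ is \emph{generic} if the following hold.
\begin{enumerate}
\item $H^0(K_v,M_\chi)=H^0(K_v,M_\chi^\vee(1))=0$ for all $v$ above $S\cup Q$.
\item For split $q\neq p$ in $S\cup Q$, there is no nonzero $U(V)(\Q_q)$-invariant functional on $\mathcal S(\{\det=0\})\otimes\tau_q\chi$.
\item For $q\ne p$ in $S\cup Q$, the character $|\cdot|^{-1/2}$ of $K_q^\times$ occurs in the normalized Jacquet module of $\theta_q(\chi)$.
\end{enumerate}
\end{definition}

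\begin{lemma}\label{lem:generic}
There are finitely many $g_i\in G_K$ and $c_i\in \cO_E$ with $c_i\ne1$, independent of $Q$, with the following property. Put $\cB(\chi)=\prod_i(\chi(g_i)-c_i)$. If $\chi$ is ramified at every prime of $Q$ and $\cB(\chi)\ne0$, then $\chi$ is generic.
\end{lemma}

\begin{proof}
Condition (1) holds above $Q$, because $M$ is unramified there and $\chi$ is ramified. At a place above $S$ it excludes finitely many local characters, none of them trivial.

For (2), filter the singular matrices by rank. The stratum of corank $j$ contributes only if a Jacquet module of $\pi_q\chi$ or its dual has a quotient on which the first block $GL_j$ acts by $|\det|^{-j/2}$ \cite{Minguez}. This never happens for $q\in Q$. For $q\in S$ it happens for finitely many values of $\chi_q(q)$. The value $1$ is not among them, by Casselman's criterion for temperedness.

For (3), suppose first that $q$ is non-split. Then $\chi_q=1$, and $\theta_q(\chi)$ is the Langlands quotient of $|\cdot|^{1/2}\rtimes\pi_q$ \cite{AG}. It embeds in $|\cdot|^{-1/2}\rtimes\pi_q$. If $q$ is split, then $\theta_q(\chi)$ is a constituent of $\one_{GL_2}\times\pi_q\chi$ \cite{Minguez}. Suppose that no segment of $\pi_q\chi$ is linked to $|\cdot|^{1/2}$, to $|\cdot|^{-1/2}$, or to their union. This induced representation is then irreducible and embeds in $|\cdot|^{-1/2}\times\pi_q\chi\times|\cdot|^{1/2}$. This covers $q\in Q$, and all but finitely many values of $\chi_q(q)$ for $q\in S$. Finally, if $\chi_q=1$ then $\theta_q(\chi)$ is the Langlands quotient of $|\cdot|^{1/2}\times\pi_q\times|\cdot|^{-1/2}$, and it has the same embedding.
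\end{proof}

\subsection{$p$-adic modular forms on $U(n+1,1)$}\label{sec:igusa}

Identify $G(\Q_p)$ with $GL_{n+2}(\Q_p)$ using $\fp$ and a basis adapted to $W,L_+,L_-$. Let $\mathsf L=GL_{n+1}\times GL_1$. By a holomorphic form of weight $\kappa$ we mean a function $F$ on $G(\Q)\backslash G(\A)$ which is killed by the lowering operators and is a highest weight vector of weight $\kappa$ for $U(n+1)\times U(1)$. At $p$ we require it to be fixed by the matrices which are upper unipotent modulo some power of $p$. An element $m\in\mathsf L(\Z_p)$ acts on $F$ in two ways: as $m_p$ at $p$, and as $m_\infty$ through the algebraic representation of weight $\kappa$.

Let $\cV$ be the Banach space of $p$-adic modular forms over $\C_p$ of a given tame level. These are the functions on the Igusa tower over the ordinary locus of the toroidal compactification which are invariant under the upper unipotent subgroup of $\mathsf L(\Z_p)$. Let $\cV^0$ be the subspace vanishing on the boundary. We recall four facts from \cite[Chapter 8]{Hida}, \cite[Section 2]{EHLS}, \cite{Hsieh} and \cite{Lan}. (These references use the similitude group, whose Shimura variety contains that of $G$ as a union of components.)

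\begin{enumerate}
\item[(I)] There is an injection $F\mapsto F^\flat$ of holomorphic forms of weight $\kappa$ into $\cV$. It commutes with $G(\A_f^p)$, and with the diagonal torus of $\mathsf L(\Z_p)$ up to the character $\kappa$. There is an integral operator $U_p$ on $\cV$ which corresponds to
$$t^\kappa p^{-n-1}\sum_{u}R(ut),\qquad t=\mathrm{diag}(1,\dots,1,p^{-1}),$$
where $u$ runs over the upper unipotent radical attached to $\mathsf L$, modulo $p$.
\item[(II)] The line $L_-$ defines an ordinary CM point. The values of $F^\flat$ above its prime-to-$p$ Hecke orbit are $c_\kappa F(m_\infty m_pg)$, for $m\in \mathsf L(\Z_p)$ and $g\in G(\A_f^p)$. Here $c_\kappa\ne0$ is a ratio of CM periods. This orbit is Zariski dense in the special fiber \cite{vH}, so these values compute the norm on $\cV$.
\item[(III)] An element of $\cV$ is constant on each boundary component. The boundary values of $F^\flat$ are $c_\kappa c'F_N(m_\infty w_pm_pg)$. Here $F_N$ is the constant term, the element $w_p\in U(H)(\Z_p)$ carries $L_+$ to the isotropic line at $\fp$, and $c'\neq0$ depends only on $\kappa_{n+1}$ and $\kappa_{n+2}$.
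\item[(IV)] The cusp forms of Iwahori level at $p$ and sufficiently regular weights span a dense subspace of $\cV^0$.
\end{enumerate}

\section{Construction of the $p$-adic theta lifts}

\subsection{The theta measure}

Let $\cO$ be a sufficiently large discrete valuation ring, finite over $W(\overline{\mathbb F}_p)$. Away from $p$, the Weil representation and the isomorphisms between its Schr\"odinger models preserve $\cO$-valued Schwartz functions. The following is the $p$-integrality of CM theta functions \cite[Section 2]{BaKo}, \cite{Finis}, written adelically.

\begin{proposition}\label{prop:measure}
Let $Y$ be a definite Hermitian space whose Fock model consists of the polynomials on $Y\otimes_K\C$, and let $\Lambda\subset Y\otimes_KK_\fp$ be a lattice. There are constants $c_0,\Omega\in\C_p^\times$ with the following property. For every $\cO$-valued $\Phi^p$ there is an $\cO$-valued measure $\nu_{\Phi^p}$ on $\Lambda$ such that
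$$\int_\Lambda P\,\Phi_p\,d\nu_{\Phi^p}=c_0\,\Omega^{\deg P}\,\theta(P\otimes\Phi_p\otimes\Phi^p)$$
for all homogeneous polynomials $P$ and all locally constant $\Phi_p$ supported on $\Lambda$. The constant $\Omega$ is independent of $Y$.
\end{proposition}

\begin{proof}
An orthogonal basis reduces us to $\dim Y=1$. Up to a fixed rescaling of the variable, the numbers $\theta(z^j\otimes\one_\Lambda\otimes\Phi^p)$ are the derivatives at $0$ of a reduced theta function $\vartheta$ of degree prime to $p$ on an elliptic curve with CM by $\cO_K$. Multiplying $\one_\Lambda$ by an additive character corresponds to Mumford's translation of $\vartheta$ by a point of $\fp$-power order.

The curve is ordinary at $p$. By the cited results, a multiple of $\vartheta$ has an integral expansion on the formal group $\hat{\mathbb G}_m$, compatible with these translations. We let $\nu_{\Phi^p}$ be the corresponding measure. Translations by torsion points of order prime to $p$ preserve integrality and are defined over unramified extensions. The translates of the characteristic function of one lattice span all $\cO$-valued $\Phi^p$ over $\cO$. Hence one constant $c_0$ serves for all of them.
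\end{proof}

\subsection{The elements $\cL_Q$}

Let $\varphi$ be an automorphic form on $U(V)$ and $P$ a homogeneous polynomial on $M_n$. Let $\Phi$ be a Schwartz function at the finite places, with $\Phi_p$ supported in $GL_n(\Z_p)$. For classical $\chi$ of infinity type $k$, put
$$\theta_\chi(\varphi,P,\Phi)=c_0\,\Omega^{nk+\deg P}\,\theta_W(\varphi\chi,P\textstyle\det^k\otimes\Phi),$$
viewed as a function on $U(W)(\A_f^p)$. By weak approximation, the class set of $U(V)$ has representatives $x_i\in U(V)(\A_f^p)$. Integration over $U(V)(\R)$ replaces $P$ by polynomials $P_i$ independent of $k$. By Proposition \ref{prop:measure},
\begin{equation}\label{eq:integral}
\theta_\chi(\varphi,P,\Phi)(g)=\sum_i\chi(\det x_i)\int P_i(X)\Phi_p(X)\chi(\det X)\,d\nu_{(x_i,g)\Phi^p}(X).
\end{equation}
This formula defines $\theta_\chi$ for every character $\chi$ of $\Gamma_Q$. The equivariance properties of theta lifts away from $p$ persist by continuity.

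Suppose that $\varphi$ and $\Phi$ are unramified at $Q$. Let $\Phi_{Q,\chi}$ be obtained from $\Phi$ by replacing $\one_{M_n(\Z_\ell)}$ with $\chi(\det)\one_{GL_n(\Z_\ell)}$ for each $\ell\in Q$. The integrand on $U(V)$ is then invariant under $GL_n(\Z_\ell)$, so the $x_i$ may be chosen independently of $Q$. Hence, for data defined over $\cO$, the function
$$\chi\mapsto\theta_\chi(\varphi,P,\Phi_{Q,\chi})(g)$$
is an element of $\cO[[\Gamma_Q]]$, after a scaling independent of $Q$. Here and below, $Q$ avoids a fixed finite set of primes containing the supports of $g$ and the $x_i$.

Choose $\varphi_0\in\tau$, $P_0$ and $\Phi_0$ with nonzero theta lift, defined over $\cO$ and unramified outside $S$. We take $P_0$ to be a highest weight vector for $U(W)$. For split $q\in S$ we take $\Phi_{0,q}$ supported in $GL_n(\Z_q)$, and we take $\Phi_{0,p}$ right invariant under the upper unipotent subgroup. This is possible because, on functions supported on $GL_n(\Q_q)$, the local lift is the action of the Hecke algebra on $\pi_q$. By weak approximation the lift is nonzero at some $g_0\in U(W)(\A_f^S)$.

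\begin{definition}
Let $\cL_Q\in\cO[[\Gamma_Q]]$ be given by $\cL_Q(\chi)=\theta_\chi(\varphi_0,P_0,(\Phi_0)_{Q,\chi})(g_0)$.
\end{definition}

Thus $\cL_\emptyset(1)\ne0$. Tamagawa's identity
$$\one_{GL_n(\Z_\ell)}=\sum_j(-1)^j\ell^{j(j-1)/2}T_j\one_{M_n(\Z_\ell)}$$
gives the norm relation. If $\chi$ is trivial on the factor of $\Gamma_{Q\cup\{\ell\}}$ at $\ell$, then
\begin{equation}\label{eq:norm}
\cL_{Q\cup\{\ell\}}(\chi)=\det(1-\mathrm{Frob}_{\mathfrak l}\mid M_\chi)\,\cL_Q(\chi),
\end{equation}
where $\mathfrak l$ is one of the two primes above $\ell$. It will not matter which one.

\begin{proposition}\label{prop:allvanish}
Suppose that $\chi$ is generic and $\cL_Q(\chi)=0$. Then $\theta_\chi(\varphi,P,\Phi)=0$ for all data unramified outside $S\cup Q$ with $\varphi\in\tau$.
\end{proposition}

\begin{proof}
Suppose first that $\Phi_q$ is supported on $GL_n(\Q_q)$ for all split $q\in S\cup Q$. By linearity we may assume that, for each such $q\ne p$, the image of $\det X$ in $\Gamma_Q$ is constant on the support. For classical $\chi'$, the lift of $\tau\chi'$ lies in $\pi\chi'$, by Howe duality and multiplicity one. It is therefore a scalar multiple of the product of the local lifts. On our data these local lifts depend on $\chi'$ only through its values on the determinants just mentioned. Hence
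$$\theta_{\chi'}(\varphi,P,\Phi)(g)=C\,\chi'(a)\,\cL_Q(\chi'),$$
with $C\in\C_p$ and $a\in\Gamma_Q$ independent of $\chi'$. By continuity this also holds at $\chi$, and the left side vanishes there.

We now remove the support condition one prime $q\ne p$ at a time. As a function of $(\Phi_q,\varphi_q)$, the lift is an invariant functional which vanishes on $\mathcal S(GL_n(\Q_q))\otimes\tau_q\chi$. It vanishes identically by condition (2) of genericity.
\end{proof}

\subsection{The $p$-adic Eisenstein series}

Let $\Psi$ be a vector in the Weil representation for $V$ and $H$. We take it to be the vacuum at infinity, spherical at $p$ and outside $S$, and nonzero at $0\in V(\A)$. For classical $\chi$, let $F_\chi$ be the theta lift of $\varphi_0\chi$ to $G$ with respect to
$$P_0\textstyle\det^k\otimes(\Phi_0)_{Q,\chi}\otimes\Psi .$$
Write the variable as $(X,y,y')$ according to the decomposition $W\oplus L_+\oplus L_-$. The polynomial does not involve $y$ or $y'$. Hence $F_\chi$ is holomorphic, with $\kappa_{n+1}=n/2$ and $\kappa_{n+2}=-n/2$.

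\begin{proposition}\label{prop:eis}
For every character $\chi$ of $\Gamma_Q$ there is a form $\cE_\chi\in\cV$, equal to a nonzero multiple of $F_\chi^\flat$ when $\chi$ is classical, with the following properties.
\begin{enumerate}
\item At split primes outside $S\cup Q$ it has the Hecke eigenvalues of $M_\chi\oplus1\oplus\eps$. It is fixed by $U_p$, and it has weight $-n/2$ for the last coordinate of the torus.
\item If $\cE_\chi\ne0$, the representation of $\prod_{q\in S\cup Q,\,q\ne p}G(\Q_q)$ which it generates has $\bigotimes_q\theta_q(\chi)$ as a subquotient, whenever $\chi$ is generic and $\cL_Q(\chi)=0$, after possibly replacing $\cE_\chi$ by the lift of other data at these primes.
\item If $\chi$ is generic and $\cL_Q(\chi)=0$, then $\cE_\chi$ and all the lifts in \textup{(2)} lie in $\cV^0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\cE_\chi=c_\kappa^{-1}\Omega^{nk}F_\chi^\flat$ for classical $\chi$. Apply Proposition \ref{prop:measure} to the sum of $\Hom(W\oplus L_+,V)$ and the conjugate of $\Hom(L_-,V)$. It expresses each value of $\cE_\chi$ in (II) by an integral like \eqref{eq:integral}, with the integrand translated by $m$. These values are measures on $\Gamma_Q$, bounded uniformly in $m$ and $g$. By (II), $\chi\mapsto\cE_\chi$ extends to a $\cV$-valued measure.

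The same construction applies when $\varphi_0\in\tau$ and the Schwartz function are changed at the primes $q\ne p$ of $S\cup Q$. By continuity, the space of forms so obtained is a quotient of the tensor product of the local coinvariants of Section \ref{sec:theta}. If it is nonzero, it has $\bigotimes_q\theta_q(\chi)$ as a quotient. This gives (2).

It suffices to check (1) for classical $\chi$, and the check applies to all these lifts. The unramified eigenvalues are those of the theta correspondence. At $p$ the Schwartz function is $\Phi_{0,p}(X)\one(y)\one(y')$, with $X$ invertible on its support. For integral $y'$, the congruence $y'+Xu_1+yu_2\equiv0\pmod p$ has $p$ solutions $(u_1,u_2)$. So $\sum_uR(ut)$ multiplies this function by $p\,|\det t|^{n/2}=p^{1+n/2}$. Since $t^\kappa=p^{n/2}$, the $U_p$-eigenvalue is $1$.

For (3), recall that $V$ is anisotropic. The constant term of the lift is therefore the theta lift to $U(W)$ of the value of the Schwartz function at $0\in V(\A)$ in the mixed model \cite{Rallis}. Consider the point $m_\infty w_pm_pg$ in (III), and let $m_0$ be the upper left $n\times n$ block of $m$. At infinity and at $p$, evaluation at $0$ sets $y=0$. It gives
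$$(P_0\textstyle\det^k)(Xm_0)\quad\text{and}\quad\Phi_{0,p}(Xm_0)\one_{M_n(\Z_p)}(X).$$
The second function vanishes unless $m_0\in GL_n(\Z_p)$, in which case it is supported in $GL_n(\Z_p)$. Outside $S\cup Q$, the Iwasawa decomposition shows that we obtain a multiple of a $U(W)$-translate of the spherical function. So every boundary value is a linear combination of numbers $\chi(\det m_0)\theta_\chi(\varphi,P,\Phi)(g')$, with data as in Proposition \ref{prop:allvanish}. This identity extends from classical $\chi$ to all $\chi$, and that proposition gives (3).
\end{proof}

We must know that $\cE_\chi$ does not vanish together with its constant term.

\begin{proposition}\label{prop:primitive}
There is an automorphic representation $\sigma$ of $U(W)$ with $\sigma_\infty\cong\pi_\infty$, and there are elements $\cL'_Q\in\cO[[\Gamma_Q]]$, such that the following hold for $M'=\rho_\sigma$.
\begin{enumerate}
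\item $\cL'_\emptyset(1)\neq0$, and the $\cL'_Q$ satisfy \eqref{eq:norm} with $M'$ in place of $M$.
\item If $\cL'_Q(\chi)\ne0$, then $\cE_\chi\neq0$.
\item There is an element $j$ of an inertia group above a split prime $v\notin S$ with $\det M'(j)=-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F$ be the form $F_\chi$ for $Q=\emptyset$ and $\chi=1$. It is nonzero, because its constant term is. Fix a split prime $v\notin S$, and let $z\in G(\Q_v)$ act by $-1$ on $W$ and by $1$ on $H$.

Suppose that $F(zg)=F(g)$ for all $g\in G(\A_f^p)$. For each $g_v\in G(\Q_v)$, the form $R(zg_v)F-R(g_v)F$ then vanishes on the dense subset $G(\Q)G(\A_f^{p,v})$. So $F$ is fixed by all conjugates of $z$, and hence by $SL_{n+2}(\Q_v)$. By strong approximation it is fixed by $SU(n+1,1)$. This is impossible, since $\kappa_{n+1}\neq\kappa_{n+2}$.

Hence for some $g_1\in G(\A_f^p)$, the form $g\mapsto F(gg_1)$ on $U(W)$ has a component in a representation $\sigma$ on which $z$ acts by $-1$. This gives (3). Decompose the $g_1$-translate of the Schwartz function into products along $W\oplus H$. We find
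$$\cE_\chi(gg_1)=\sum_i\theta_\chi\bigl(\varphi_i,P_0,(\Phi_i)_{Q,\chi}\bigr)(g),\qquad g\in U(W)(\A_f^p).$$
Here the $\varphi_i$ are irreducible components of products of $\varphi_0$ with theta series attached to $H$. They are independent of $Q$ and $\chi$, have archimedean type $\tau_\infty$, and are defined over $\cO$ up to a common scalar.

Let $\cL'_Q(\chi)$ be the partial sum over those $\varphi_i$ whose Satake parameters correspond to $\sigma$ at almost all split primes. We evaluate it at a fixed $g$ where it is nonzero for $Q=\emptyset$ and $\chi=1$. This gives (1). The other terms have different Hecke eigenvalues as functions of $g$, which gives (2).
\end{proof}

\section{The Eisenstein congruence}

\begin{theorem}\label{thm:converse}
Let $\chi$ be a character of $\Gamma_Q$ with values in a finite extension of $\cO$, ramified at every prime of $Q$. If $\cL_Q(\chi)=0$ and $\cL'_Q(\chi)\cB(\chi)\neq0$, then
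$$\dim\Sel(M_\chi[s])\ge2.$$
\end{theorem}

\begin{proof}
Enlarge $\cO$ to contain the values of $\chi$. Let $\Sigma$ be the set of places above $S\cup Q$. By Lemma \ref{lem:generic}, $\chi$ is generic.

\emph{Step 1: a Hecke algebra.} By Propositions \ref{prop:eis} and \ref{prop:primitive}, the $p$-adic lifts of $\tau\chi$ form a nonzero space of cusp forms. Its Jacquet module at the primes $q\neq p$ of $S\cup Q$ contains the exponent $|\cdot|^{-1/2}$ at all these primes simultaneously. Choose a small level with an Iwahori factorization at each $q$. By Casselman's canonical lifting, the space contains an eigenform for the normalized operators $U_a$, for contracting $a\in K_q^\times$, with eigenvalues $|a|^{-1/2}$.

Consider the commutative $\cO$-algebra generated by these operators and those of Proposition \ref{prop:eis}(1). Complete it with respect to its action on finite sums of the classical spaces in (IV). By (IV), our eigenform defines a continuous homomorphism $x$ on the completion. Let $\TT$ be the reduced quotient of the local factor through which $x$ factors.

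An operator all of whose classical eigenvalues vanish is nilpotent, because the local spaces of invariants have bounded dimension. So the classical points are Zariski dense in $\Spec\TT$. Their Galois representations glue to a determinant over $\TT$. The ring $\TT$ is topologically generated by finitely many elements over the image of a pseudo-deformation ring, and so it is Noetherian \cite{Chenevier}. At $x$ the determinant is $M_\chi\oplus1\oplus\eps$.

\emph{Step 2: local subrepresentations.} We claim that for each $v\in\Sigma\setminus\{\fp\}$ there is a character $\xi_v:G_{K_v}\to\TT^\times$, trivial at $x$, with the following property. At every point $y$ of $\Spec\TT[1/p]$, the semisimple representation $\rho_y$ contains $\xi_v(y)$ as a $G_{K_v}$-subrepresentation.

This is a closed condition on $y$. Indeed, it defines a closed conjugation-invariant subset of the representation variety, it passes to semisimplifications, and the quotient map sends closed invariant sets to closed sets. So we may assume that $y$ is classical, and hence tempered.

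Let $v\nmid p$. The $U_a$ are units in $\TT$, and they define a character $\xi$ of $K_v^\times$ which occurs in the Jacquet module at $y$. For a tempered representation, such a character has the form $\xi_0|\cdot|^{(d-1)/2}$, where $\xi_0\otimes S_d$ is a summand of the parameter \cite{Moeglin}. It lies in the kernel of the monodromy operator. By Theorem \ref{thm:galois}, we may take $\xi_v=\xi|\cdot|^{1/2}$.

At $p$, the smallest archimedean exponent of $y$ is $a_{n+2}=\kappa_{n+2}+(n+1)/2$. If $\xi$ is the corresponding exponent of the Jacquet module, the $U_p$-eigenvalue is $p^{-a_{n+2}}\xi(p)^{-1}$. This is a unit, so the corresponding rank one quotient of the filtered $(\varphi,N)$-module is weakly admissible. Thus $\rho_y|_{G_{K_\fp}}$ has a quotient character $\delta$, given by
$$\delta(p)=U_p^{-1},\qquad\delta(t)=t^{\kappa_{n+2}+(n+2)/2}\quad(t\in\Z_p^\times).$$
These formulas make sense over $\TT$, and they give $\delta=\eps$ at $x$. We take $\xi_{\fpb}=\eps(\delta^c)^{-1}$. This proves the claim.

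\emph{Step 3: an irreducible deformation.} Take an irreducible component through $x$. After normalizing it in a finite extension, its generic representation is a sum of absolutely irreducible ones. Let $\rho_1$ be the summand whose specialization at a chosen point above $x$ contains $1$.

Suppose that $\rho_1$ is a character. At a classical point, $\rho_1\rho_1^c\eps^{-1}$ is semistable at $p$, of weight zero and $c$-invariant. So it has finite order and is unramified at $p$. There are only finitely many such characters which are unramified outside $\Sigma$ and have a given reduction. Hence $\rho_1\rho_1^c\eps^{-1}$ is constant of finite order. But it equals $\eps^{-1}$ at $x$. Therefore $\dim\rho_1>1$.

Choose a curve through our point on which the summands remain generically absolutely irreducible, and pass to its normalization. We obtain representations over a discrete valuation ring. Since $1$ has multiplicity one, $\rho_1$ has a lattice whose reduction $Z$ has $1$ as its only irreducible quotient \cite{BC}. Write
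$$0\to Y\to Z\to1\to0 .$$
The constituents of $Y\ne0$ are among $M_\chi$ and $\eps$. Neither has local invariants at a place of $\Sigma$. So the lines of Step 2 lie in $\rho_1$, and their reductions split this sequence at every $v\in\Sigma\setminus\{\fp\}$.

\emph{Step 4: a Selmer class.} Suppose that $Y$ has $\eps$ as a quotient. Then $Z$ gives a nonzero class in $H^1(K,\eps)$ which is unramified outside $\fp$ and trivial at $\fpb$. By Kummer theory it is a multiple of the class of a generator of a power of $\fp$. The $\fpb$-adic logarithm of this generator is nonzero, a contradiction.

So $Y$ has $M_\chi$ as a quotient, and $Z$ gives a nonzero class $z\in\Sel(M_\chi)$. The conjugate dual of $\rho_1$ also contains $M_\chi$ in its reduction, and so it equals $\rho_1$. Hence $\rho_1$ is the whole representation, and there is a non-split sequence
$$0\to\eps\to Y\to M_\chi\to0 .$$
The quotient $\delta$ at $\fp$ gives a nonzero $G_{K_\fp}$-map $Z\to\eps$. By genericity it is nonzero on the subrepresentation $\eps$. Let $Z^+$ be its kernel and $Y^+=Y\cap Z^+$, so that $Y^+\cong M_\chi$.

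\emph{Step 5: the cyclotomic height.} If $\dim\Sel(M_\chi)\ge2$ we are done, since this group injects into $\Sel(M_\chi[s])$. Suppose that it is spanned by $z$. We must show that $z$ lifts to $M_\chi[s]$. This means that $\beta(z)=0$, where $\beta$ is the cyclotomic Bockstein map.

Let $C(N,N^+)$ be the Selmer complex \cite{Nekovar} of $N$ with local condition $N^+$ at $\fp$ and zero at the other places of $\Sigma$. There is an exact triangle
$$C(\eps,0)\to C(Y,Y^+)\to C(M_\chi,M_\chi).$$
The local splittings of Step 3 and the subspace $Z^+$ refine the class of $Z$ to an element $\tilde z\in H^1(C(Y,Y^+))$ lifting $z$. So $\beta(z)$ is the image of $\beta(\tilde z)$, and it is killed by the connecting map
$$H^2(C(M_\chi,M_\chi))\to H^3(C(\eps,0)).$$
By global duality, both groups are one-dimensional. The cokernel of this map injects into $H^3(C(Y,Y^+))$, which is dual to a subspace of $\Hom_{G_K}(Y,\eps)=0$. So the connecting map is an isomorphism, and $\beta(z)=0$.
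\end{proof}

\section{$p$-adic analysis of tamely ramified families}

\subsection{Ultraprimes}

Fix a non-principal ultrafilter on the natural numbers. All limits over $N$ are taken along it. Let $\bG$ be the ultrapower of $G_K$. Continuous $E$-representations of $G_K$ extend to $\bG$ by taking limits.

By an \emph{ultraprime} $\bl$ we mean a sequence of primes of $\overline\Q$ above split primes $\ell_N$, such that $\ell_N\to1$ in $\Z_p$ and the Frobenius element $g_\bl\in\bG$ satisfies $\gamma(g_\bl)\ne0$. Let $g\in\bG$ satisfy $\eps(g)=1$ and $\gamma(g)\ne0$. By the Chebotarev theorem, there is an ultraprime whose Frobenius agrees with $g$ on any given sequence of finite extensions of $K$.

The $\lambda_{\ell_N}$ converge to a homomorphism $\lambda_\bl:\bG\to\Z_p$, which maps the inertia group at $\bl$ onto $h\Z_p$. For a finite set $\bQ$ of ultraprimes, put $\Gamma_\bQ=\Z_p\times\Z_p^\bQ$. Let $\bO$ be the ultrapower of $\cO$ modulo the elements divisible by all powers of a uniformizer $\varpi$. It is a complete discrete valuation ring, with fraction field $\bE$. The uniform integrality in Section 3 gives limits
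$$\cL_\bQ,\ \cL'_\bQ,\ \cB\in\bO[[\Gamma_\bQ]].$$
They satisfy \eqref{eq:norm}, up to a unit, with the Euler factors $\det(1-g_\bl\mid M_\chi)$ and $\det(1-g_\bl\mid M'_\chi)$. Indeed, since $\eps(g_\bl)=1$, the Euler factors at $\bl$ and $\bar\bl$ differ by a unit. They are nonzero modulo $\varpi$ because $\gamma(g_\bl)\neq0$. In particular $\cL_\bQ\ne0$.

Let $\mu(\bQ)$ be the exponent of the largest power of $\varpi$ dividing $\cL_\bQ$. By \eqref{eq:norm}, it does not increase when $\bQ$ grows. \emph{Fix a set $\bQ_0$ for which $\mu(\bQ_0)$ is minimal.}

The Selmer complexes computing $\Sel$ over $\cO_E[[\Gamma_{Q_N}]]$ have minimal models of bounded rank. They converge to a perfect complex over $\cO_E[[\Gamma_\bQ]]$, and similarly for $M[s]$. We use these complexes to define $\Sel(M_b)$ and $\Sel(M_b[s])$ for a character $b$ of $\Gamma_\bQ$. For $E$-valued $b$, classes are represented by cocycles on $\bG$. Local and global duality pass to the limit; see \cite[Section 2]{Sweeting}. The local cohomology at $\bl$ is that of two commuting operators, $g_\bl$ and a generator of inertia. It vanishes if either has no fixed vector.

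\begin{lemma}\label{lem:gstar}
There is an $h$-th power $g_*\in G_K$ with $\eps(g_*)=1$ and $\gamma(g_*)\ne0$ whose eigenvalues on $M$ and $M'$ are congruent to $1$ modulo $p$ and different from $1$. We may further require that its eigenvalues on $M$ be distinct and that $\det M(g_*)\ne1$.
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the reductive Lie algebra of the image of $(M,M',\eps,\gamma)$. The Sen operators at $\fp$ and $\fpb$ are semisimple elements of $\mathfrak g\otimes\C_p$ \cite{Sen}. Conjugate them into one Cartan subalgebra $\mathfrak t$. Their difference is killed by $d\eps$ but not by $d\gamma$. By (D), its eigenvalues on $M$ and $M'$ are positive integers.

The weights of $\mathfrak t$ on $M$ are distinct, by regularity. They remain distinct on $\ker d\eps$. Otherwise two of them would differ by a nonzero integer multiple of $d\eps$, and the logarithm of a Frobenius element would contradict purity. So each of our requirements defines a nonempty Zariski open subset of $\ker d\eps\subset\mathfrak g$. Exponentiate a small element of their intersection.
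\end{proof}

Multiplying by elements of inertia, we may regard $g_*$ as an element of $\bG$ killed by $\lambda_\bl$ for all $\bl$ in a given set $\bQ$.

\begin{definition}
An $E$-valued character $b$ of $\Gamma_\bQ$ is a \emph{good point} if the following hold.
\begin{enumerate}
\item $\cL_\bQ(b)\cL'_\bQ(b)\cB(b)\ne0$, and the local cohomology of $M_b$ vanishes at $\bQ$.
\item $b(g_*)$ is so close to $1$ that Lemma \ref{lem:gstar} holds for $M_b$ and $M'_b$ with the same $g_*$.
\end{enumerate}
An ultraprime $\bl\notin\bQ$ is \emph{neutral} if $g_\bl$ has no eigenvalue $1$ on $M_b$ or $M'_b$. It is \emph{Kolyvagin} if $1$ is a simple eigenvalue on $M_b$ and is not an eigenvalue on $M'_b$.
\end{definition}

The trivial character is good for $\bQ=\emptyset$. Goodness is an open condition. Adding a neutral ultraprime to $\bQ$ preserves both goodness and the Selmer complex at $b$.

Let $\bk$ be a Kolyvagin ultraprime. At each of $\bk$ and $\bar\bk$, the group $H^0(M_b)$ is a line, and $H^1(M_b)$ is spanned by $\lambda_\bk\cup H^0$ and $\gamma\cup H^0$. For $u\in\mathbb P^1$, let $\cF_u$ be the local condition at $\bk$ and $\bar\bk$ given by $H^0$ in degree zero and by
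$$(\lambda_\bk+u\gamma)\cup H^0$$
in degree one. These conditions are self-dual. They form one of the two rulings of Lagrangian planes in the quadratic space $H^1(K_\bk,M_b)\oplus H^1(K_{\bar\bk},M_b)$. The condition $\cF_\infty$ is the unramified one. All of them make sense for $M_b[s]$, and over the hypersurface
$$\mathcal P=\{\chi:\chi(g_\bk)=b(g_\bk)\}$$
in the character space of $\Gamma_\bQ$.

Near $b$, a self-dual Selmer complex of $M_\chi[s]$ has a minimal model in degrees $1$ and $2$. Its differential can be written as a square matrix
\begin{equation}\label{eq:matrix}
A+sB,\qquad A\text{ alternating},\quad B\text{ symmetric}.
\end{equation}
This follows from global duality and the sign in Theorem \ref{thm:galois}, as in \cite{MR}. The Selmer group of $M_\chi$ is the kernel of $A(\chi)$. That of $M_\chi[s]$ has dimension at least $2$ if and only if $\det(A+sB)(\chi)=0$ modulo $s^2$. Let $w$ be an additive character of $\Gamma_\bQ$. On the kernel, the derivative of the matrix in the direction $w$ is the Bockstein pairing
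$$\langle x,y\rangle_w=\inv(w\cup x\cup y^c).$$

\subsection{Variation of the Selmer complex}

Let $R=E[s]/s^2$, with the involution $\bar s=-s$. Let $b$ be a good point. Let $H_E$ and $H_R$ be the Selmer groups of $M_b$ and $M_b[s]$, possibly with a condition $\cF_u$ at a Kolyvagin ultraprime, where $u\in E$. Multiplication by $s$ embeds $H_E$ in $H_R$. So a functional $f\in\Hom_R(H_R,R)$ induces $f_0\in\Hom_E(H_E,E)$, by $f(sx)=sf_0(x)$.

\begin{proposition}\label{prop:versal}
Let $f,f'\in\Hom_R(H_R,R)$. There is a linear combination $w$ of the characters $\lambda_\bl$ of finitely many neutral ultraprimes such that
$$\langle x,y\rangle_w=f(x)\overline{f'(y)}-f'(x)\overline{f(y)}\qquad(x,y\in H_R),$$
and such that the same formula holds on $H_E$ with $f_0$ and $f_0'$. We may take $w$ trivial on the decomposition groups at any given finite set of ultraprimes. In particular, every alternating form on $H_E$ is a Bockstein pairing.
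\end{proposition}

\begin{proof}
Let $\bG'\subset\bG$ be the kernel of the action on $M$, $M'$, their conjugates, $\eps$ and $\Gamma_\bQ$. The quotient $\bG/\bG'$ is a $p$-adic Lie group with reductive Lie algebra. This Lie algebra acts semisimply on $M_b$, without invariants because of $g_*$. So $H^1(\bG/\bG',M_b)=0$, and the same holds for $M_b[s]$ and for the conjugates. Hence $H_R$ injects into $\Hom(\bG',M_b[s])$. Consider the evaluation map
$$\bG'\to\Hom_R(H_R,M_b[s])\oplus\Hom_R(H_R,M_b[s]^c),\qquad g\mapsto\bigl(x\mapsto x(g),\ x\mapsto x(cgc)\bigr).$$

We claim that its image spans the target over $E$. The representations $M_b$ and $M_b^c$ are absolutely irreducible. They are not isomorphic, since $\det M_b(g_*)\neq\pm1$. Their deformations to $R$ have non-constant trace. So $E[\bG]$ surjects onto $M_n(R)\times M_n(R)$. The span of the image is therefore $M_b[s]\otimes N_1\oplus M_b[s]^c\otimes N_2$, for submodules $N_i$ of $\Hom_R(H_R,R)$. By injectivity, no nonzero element of $H_R$ is killed by $N_i$. Since $R$ is self-injective, the claim follows.

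Now let $g_1,g_2\in\bG'$. We work modulo $p^k$ at index $N$, after scaling classes by a fixed power of $p$, and then pass to the limit. For $x,y$ in a generating set of $H_R$ or $H_E$, the class $x\cup y^c$ in the Brauer group is everywhere locally trivial. So $x\cup y^c=d\omega$ for a cochain $\omega$. Choose ultraprimes $\bl$ and $\bl'$ whose Frobenius elements are $g_*[g_1,g_2]$ and $g_*$ in a large extension, over which $x$, $y$ and $\omega$ are defined. They are neutral. Put $w=\lambda_\bl-\lambda_{\bl'}$.

At a split place $v\nmid\ell$, the value $\lambda_\ell(\mathrm{Frob}_v)$ is the Kummer symbol at $\ell$ of an element of $K^\times$ depending only on $v$. A commutator of elements fixing $\mu_{p^k}$ acts trivially on Kummer extensions. By enlarging our extension, we may therefore arrange that $w$ is locally trivial at all the given places and wherever $\omega$ ramifies.

At a place $v$ above $\bl$ or $\bl'$ there is a unique $m_v$ with $x|_v=dm_v$. The definition of the global duality pairing now gives
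$$\langle x,y\rangle_w=\pm\sum_{v\mid\bl\bl'}\inv_v\bigl(w\cup(\omega-m_v\cup y^c)\bigr).$$
Each cocycle $\omega-m_v\cup y^c$ is unramified, so each term is $\pm h$ times its value at Frobenius. Multiplying Frobenius by $[g_1,g_2]$ does not change the values of $x$ and $y^c$. It changes the value of $\omega$ by
$$\pm\bigl(\langle x(g_1),y(cg_2c)\rangle-\langle x(g_2),y(cg_1c)\rangle\bigr).$$
The conjugate places contribute the same expression with $cg_ic$ in place of $g_i$. The sign is the same, because $c$ negates both $\lambda_\bl$ and the Tate twist.

Thus $\langle x,y\rangle_w$ is given by a formula which is bilinear in the images of $g_1$ and $g_2$. By the claim, linear combinations of such $w$ realize its value at the pair $(f\cdot m,0)$, $(0,f'\cdot m')$, where $\langle m,m'\rangle=1$. As the pairing on $M$ is symmetric, this value is $\pm h$ times the required form, on both $H_R$ and $H_E$.
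\end{proof}

\subsection{The zero of an Euler factor}\label{sec:key}

Theorem \ref{thm:converse} applies only when the tame characters have finite order. The following lemma removes this restriction.

\begin{lemma}\label{lem:density}
Let $f,\cG\in\bO[[X,T_0,\dots,T_d]]$. Suppose that $f$ is irreducible, lies in $\mathfrak P=(\varpi,X,T_0)$, and does not lie in $(\varpi,T_0)$. Suppose that $\cG$ vanishes at every zero of $f$ at which all the $1+T_i$ are $p$-power roots of unity of sufficiently large order. Then $f$ divides $\cG$.
\end{lemma}

\begin{proof}
Suppose not. The localization at $\mathfrak P$ is regular of dimension three, so only finitely many of its primes contain $f$ and $\cG$. Choose a $p$-power cyclotomic polynomial $\phi$ in $1+T_0$, of large degree, which lies in none of these primes of residue characteristic zero. Then
$$\varpi^e\,a\in(f,\cG,\phi)\quad\text{for some $e\ge0$ and some $a\notin\mathfrak P$.}$$
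Write $f=\sum f_iX^i$ and $a=\sum a_iX^i$. Then $f_0\in(\varpi,T_0)$, whereas $a_0$ and some $f_D$ with $D\ge1$ do not lie in this ideal.

Specialize $T_0$ to a root of $\phi$. Then $|f_0|\le\rho<1$, with $\rho$ independent of the other variables. Specialize $1+T_1,\dots,1+T_d$ to roots of unity of large and rapidly increasing orders. The lexicographically first monomial of $a_0f_D$ modulo $(\varpi,T_0)$ then dominates, so $|a_0f_D|$ can be made arbitrarily close to $1$. By the Newton polygon, $f$ has a zero $X$ with
$$|X|\le|f_0/f_D|^{1/D}<|a_0|.$$
At this point $f$, $\cG$ and $\phi$ vanish but $a$ does not. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:key}
Let $b$ be a good point for a set $\bQ\supset\bQ_0$, and let $\bk$ be a Kolyvagin ultraprime. Let $\bE[[t]]$ be the completed local ring of $\mathcal P$ at $b$. There is a $u\in\bE[[t]]$ such that the matrix \eqref{eq:matrix} for the local condition $\cF_u$ satisfies
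$$\det(A+sB)=0\quad\text{in }\bE[[t]][s]/s^2.$$
\end{proposition}

\begin{proof}
Put $\cL=\cL_{\bQ\cup\{\bk\}}$. Every character near $b$ can be written uniquely as $\chi\exp(t_0\lambda_\bk+y\gamma)$ with $\chi\in\mathcal P$. On $t_0=0$, relation \eqref{eq:norm} shows that $\cL$ is $y$ times a unit near $b$. So exactly one irreducible factor $f$ of $\cL$ vanishes at $b$, and its zero locus near $b$ is a graph
\begin{equation}\label{eq:graph}
y=t_0\,u(t_0,t).
\end{equation}
The condition $\dim\Sel(M_\chi[s])\ge2$ is defined by the vanishing of certain minors of a differential in the Selmer complex. We show that $f$ divides each of them.

Replace $\Gamma_{\bQ\cup\{\bk\}}$ by a group containing it with finite index, having as a basis $p^{-a}$ times the image of $g_\bk$ and $p^{-a}$ times the generators of the tame factors. This is \'etale near $b$. We obtain coordinates $X,T_0,\dots,T_d$, where $T_0$ corresponds to $\bk$, and we lift $b$ to a point with $T_0=0$.

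Since $\bQ\supset\bQ_0$, setting $T_0=0$ does not change the power of $\varpi$ dividing $\cL$. So $f\notin(\varpi,T_0)$. Let $\alpha$ be the eigenvalue of $g_\bk$ on $M$ with $\alpha\, b(g_\bk)=1$. Then $f|_{T_0=0}$ has a factor in common with the polynomial $\alpha(1+X)^{p^a}-1$, whose reduction is a power of $X$. So $f\in(\varpi,X,T_0)$.

Let $\cG$ be the product of one of the minors, of $\cL'_{\bQ\cup\{\bk\}}\cB$, and of a nonzero coefficient of $\cL$ as a series in $X$. Specialize the $1+T_i$ to roots of unity of large order. If $\cL$ becomes zero, so does $\cG$. Otherwise fix a closed disc in $X$, on which $\cL$ has $D$ zeros. For almost all $N$, the $N$-th approximant of $\cL$ has the same norm and the same number of zeros on this disc. By Theorem \ref{thm:converse}, it divides the $D$-th power of the approximant of $\cG$ there, with a quotient bounded independently of $N$. In the limit, $\cL$ divides $\cG^D$ on the disc.

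By Lemma \ref{lem:density}, $f$ divides $\cG$. It does not divide $\cL'_{\bQ\cup\{\bk\}}\cB$, which is nonzero at $b$. Nor does it divide a nonzero series independent of $X$, since it would then lie in $(\varpi,T_0)$. So $f$ divides the minor.

It follows that the Selmer group of $M_\chi[s]$, with no condition at $\bk$ and $\bar\bk$, has rank at least two along \eqref{eq:graph}. Work over the discrete valuation ring $\mathrm{Frac}(\bE[[t]])[[t_0]]$ and reduce modulo $t_0$. We obtain two independent classes at the generic point of $\mathcal P$ which deform in the direction $\lambda_\bk+u(0,t)\gamma$. Their localizations at $\bk$ and $\bar\bk$ are killed by cup product with this character. Hence they satisfy $\cF_{u(0,t)}$, and we take $u=u(0,t)$.
\end{proof}

\section{The vanishing of the Selmer group}

We now prove Theorem \ref{thm:main}. Suppose that $\Sel(M)\ne0$. Let $r\in\{1,2\}$ have the same parity as its dimension.

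\subsection{Choice of a base point}

\begin{lemma}\label{lem:base}
There are a set $\bQ\supset\bQ_0$, a good point $b$ and an element $g\in\bG$ with the following properties.
\begin{enumerate}
\item $\dim\Sel(M_b)=r$, and if $r=1$ then $B(b)\ne0$.
\item $\eps(g)=1$, $\gamma(g)\neq0$, and $g$ is topologically unipotent on $M_b$.
\item For all $m\ge0$, the number $1$ is a simple eigenvalue of $g^{p^m}$ on $M_b$ and is not an eigenvalue on $M'_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:versal} at the trivial character. We obtain directions $w_i$ whose Bockstein pairings form a basis of the alternating forms on $\Sel(M)$, and which are locally trivial at $\bQ_0$. On the space of characters $\exp(y\gamma+\sum t_iw_i)$, the function $y$ and the entries of $A$ above the diagonal are coordinates near $1$. Choose a point $b$ near $1$ at which $y\ne0$ and $A$ has corank $r$. The Euler factors of $M_b$ and $M'_b$ at $\bQ_0$ depend only on $y$, and they are nonzero for small $y\neq0$. So $b$ remains good when we add $\bQ_0$.

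Suppose that $r=1$ and $B(b)=0$. Then $H_R\cong R$. Proposition \ref{prop:versal}, with $f=sf'$ and $f'$ an isomorphism, gives a direction in which $B$ has nonzero derivative. Moving $b$ slightly, we obtain (1).

Add one more neutral ultraprime $\bl$. If $r=2$, add also a direction $w$ with nonzero Bockstein pairing. Let $j$ be as in Proposition \ref{prop:primitive}. For large $k$, let $g$ act on $M$, $M'$, $\eps$ and $\gamma$ as $g_*^{p^k}j$ does. Adjust it by inertia so that $\lambda_\bl(g)=h$ and the other tame characters vanish on it.

The $n$ eigenvalues of $g$ on $M$ are close to $1$ and distinct modulo roots of unity. Since $\det M'(g)\equiv-1$, at most $n-1$ of its eigenvalues on $M'$ are congruent to $1$. So there is an eigenvalue $\alpha$ on $M$ such that $\alpha\mu_{p^\infty}$ contains no eigenvalue on $M'$.

As $k\to\infty$, we have $\alpha\,b(g)\to1$. Replace $b$ by a nearby point $b\exp(t\lambda_\bl+t'w)$. Choose $t$ so that $\alpha\,b(g)=1$ at the new point. If $r=1$, take $t'=0$. If $r=2$, choose $t'$ by the implicit function theorem so that $A$ still vanishes. All three properties now hold.
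\end{proof}

For $m\ge0$ and $g'\in\bG'$, an ultraprime $\bk$ with Frobenius $g_\bk=g^{p^m}g'$ is Kolyvagin. The localizations of $x\in\Sel(M_b)$ at $\bk$ and $\bar\bk$ are the images of $x(g_\bk)$ and $x(cg_\bk c)$ in the one-dimensional spaces of coinvariants.

\subsection{The case $r=2$}

The image of $\bG'$ under the evaluation map of Proposition \ref{prop:versal} is a subgroup which spans the target. It is therefore Zariski dense. So we may choose $g'$ such that localization maps $\Sel(M_b)$ isomorphically onto the plane $\cF_\infty$. By global duality, the Selmer group with no condition at $\bk$ and $\bar\bk$ is then equal to $\Sel(M_b)$.

Since $\cF_u\cap\cF_\infty=0$ for $u\ne\infty$, the Selmer group for $\cF_u$ vanishes at $b$ for every finite $u$. This contradicts Proposition \ref{prop:key}.

\subsection{The case $r=1$}

Let $x$ span $\Sel(M_b)$. We first choose $\bk$ so that $x$ is locally trivial at $\bk$ and $\bar\bk$. Consider the cocycle $z=(x,x^c)$, and the $\Z_p$-module $\Lambda=z(\bG')$. Modulo $\Q_p\Lambda$, the cocycle factors through $\bG/\bG'$. There it is a coboundary, by the vanishing used in Proposition \ref{prop:versal}. So we may assume that $z$ takes values in $\Q_p\Lambda$. Since $z(g^{p^m})\to0$, we have $z(g^{p^m})\in\Lambda$ for large $m$. Then $z(g^{p^m}g')=0$ for some $g'\in\bG'$, as required.

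The Selmer group with no condition at $\bk$ and $\bar\bk$ localizes onto a Lagrangian plane which meets $\cF_\infty$ trivially. This plane is therefore $\cF_{u_0}$ for some $u_0\in E$. So the Selmer group for $\cF_u$ at $b$ is $Ex$ if $u\ne u_0$, and it is a three-dimensional space $H_E$ if $u=u_0$.

The class $x$ comes from the Selmer complex whose local condition at $\bk$ and $\bar\bk$ is $H^0$ alone. This complex maps to the one for each $\cF_u$. Hence the cyclotomic pairing $B(x,x)$ at $b$ is independent of $u$. It is nonzero by Lemma \ref{lem:base}.

Let $H_0\subset H_E$ be the radical of $B(b)$ for $\cF_{u_0}$. It lifts to a free direct summand of $H_R$. By Proposition \ref{prop:versal}, we may enlarge $\bQ$ so that $\mathcal P$ has the following tangent directions.
\begin{enumerate}
\item[(a)] Directions whose Bockstein pairings span the alternating forms on $H_E$.
\item[(b)] A direction $w$ whose pairing vanishes on $H_E$, and equals $s$ times a nondegenerate symmetric form on the lift of $H_0$.
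\end{enumerate}
For (b), sum the forms attached to the pairs $(sf_i,f_i)$, where the $f_i$ are coordinates on that lift.

Now let $u\in\bE[[t]]$ be given by Proposition \ref{prop:key}. If $u(0)\ne u_0$, the matrix has size one and determinant $sB(x,x)\ne0$. So $u(0)=u_0$, and the matrix has size three. Choose a basis $e_1,e_2,e_3$ with $e_3=x$ at $b$, and write $A(y,z)=\det(a,y,z)$ with $a=(a_1,a_2,a_3)$. The adjugate of $A$ is $aa^{\mathsf T}$, so Proposition \ref{prop:key} says that
\begin{equation}\label{eq:quadric}
B(a,a)=0\quad\text{in }\bE[[t]].
\end{equation}

Consider for a moment $u$ as an independent variable. The class $x$ satisfies every $\cF_u$. No class with nonzero localization deforms to first order in $u$, because the planes of a ruling separate to first order. So $\partial a/\partial u$ is a nonzero multiple of $e_3$ at $b$. In particular, substituting $u=u(t)$ does not affect the differentials of $a_1$ and $a_2$. By (a), these are independent.

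Put $I=(a_1,a_2)$, so that $\bE[[t]]/I$ is regular. Since $B(e_3,e_3)$ is a unit, \eqref{eq:quadric} gives $a_3\in I$. Write $a_3=c_1a_1+c_2a_2$. Reading \eqref{eq:quadric} in $I^2/I^3$, we see that $B$ vanishes modulo $I$ on the plane spanned by $e_1+c_1e_3$ and $e_2+c_2e_3$. A ternary form with an isotropic plane is degenerate. Hence
\begin{equation}\label{eq:detB}
\det B\in I .
\end{equation}

Finally, differentiate in the direction $w$ of (b). The derivative of $a$ is $(\partial_wu)\,\partial a/\partial u$, a multiple of $e_3$. So $w$ is tangent to the zero locus of $I$. Since $a_3\in I$, it follows that $\partial_wu=0$. Therefore $\partial_wA=0$, and $\partial_wB$ is nondegenerate on the radical $H_0$ of $B(b)$. Along a formal arc in the zero locus of $I$ with tangent $w$, the determinant of $B$ then vanishes to order exactly $\dim H_0$. This contradicts \eqref{eq:detB}.

Both cases are impossible. Hence $H^1_f(K,M)=\Sel(M)=0$, and Theorem \ref{thm:main} is proved. \qed

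\end{document}
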